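\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\Gh}{\widehat{\mathbb G}}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Full duality for coactions of regular quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

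\begin{abstract}
We prove Mansfield's imprimitivity theorem for full crossed products for
every coaction and every closed quantum subgroup of a regular locally
compact quantum group, and we observe that it fails for every non-regular
one. For discrete groups this is the theorem of Echterhoff and Quigg. The
most general earlier version, due to Vaes, assumes strong regularity. Our
main step is to prove that every regular locally compact quantum group is
strongly regular, that is, satisfies the Stone--von Neumann theorem. This
answers a question left open by Vaes. As applications we obtain Katayama
duality and Green's imprimitivity theorem for full crossed products by
arbitrary regular quantum groups.
\end{abstract}

\maketitle

\section{Introduction}

Imprimitivity theorems describe the representations attached to a subgroup
in terms of representations attached to a homogeneous space. For actions of
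a locally compact group $G$ the basic result is due to Green \cite{green}.
Its counterpart for a coaction $\delta$ of $G$ on a $C^*$-algebra $A$ is a
Morita equivalence between
\begin{equation}\label{eq:mansfield}
A\times_\delta\widehat G\times_{\hat\delta|}H
\qquad\text{and}\qquad A\times_{\delta|}\widehat{G/H},
\end{equation}
which Mansfield \cite{man} found for amenable closed normal subgroups $H$.
For reduced crossed products the restrictions on $H$ can be dropped
\cite{ekr,hr}. To reach all covariant representations, however, one needs
\eqref{eq:mansfield} for full crossed products.

Such a theorem was proved for dual coactions in \cite{ekr}. Echterhoff and
Quigg \cite[Theorem 3.1]{eq} then proved it for every coaction and every
subgroup of a \emph{discrete} group. In their theorem $A$ is replaced by the
maximal completion $C^*(\A)$ of the associated Fell bundle $\A$, and the
right side of \eqref{eq:mansfield} is an algebra $C^*(\A\times G/H)$ that is
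universal for covariant representations. Once maximal coactions of locally
compact groups had been introduced \cite{ekq}, Kaliszewski and Quigg
\cite{kq} treated closed normal subgroups of locally compact groups.
Buss and Echterhoff \cite{be} covered all closed subgroups by means of
generalized fixed-point algebras.

The widest class of acting objects was reached by Vaes \cite{vaes:ind}. He
proved versions of the theorems of Green and Mansfield, full as well as
reduced, for closed quantum subgroups of any \emph{strongly regular} locally
compact quantum group. Here $\G$ is called regular \cite{bs}, respectively
strongly regular, if
\[
C_0(\G)\times_{r}\G\cong\K(L^2(\G)),\qquad\text{respectively}\qquad
C_0(\G)\times\G\cong\K(L^2(\G)).
\]
The first condition concerns one concrete representation. The second says
that this is the only irreducible covariant representation; it is the
Stone--von Neumann theorem for $\G$ (see \cite{hhkt}). Vaes records in
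\cite[\S2.3]{vaes:ind} that it is not known whether the two conditions
differ. Kitamura \cite{kit} observed that regularity suffices for the
reduced theory. For the full theory the question appears to have stayed
open, and strong regularity is still a separate hypothesis in
\cite{hhkt,cdk}.

The purpose of this paper is to determine exactly which quantum groups admit
the full imprimitivity theorem. The essential new result is
Theorem~\ref{svn}: \emph{every regular locally compact quantum group is
strongly regular}. No amenability, unimodularity or separability is assumed.
It follows that the results of \cite{vaes:ind} hold for all regular quantum
groups.

To prove this we regard a covariant representation of $(C_0(\G),\G)$ as a
representation of a twisted convolution algebra $L^1(\G\times\Gh)$, and we
show that for each $f$ in this Banach algebra the operator
$h\mapsto f^2hf^2$ is compact. Its spectral radius is then attained at an
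eigenvector, and so can be estimated in the standard representation.
Regularity gives compactness of the corresponding operators on $L^2$ without
much effort. The difficulty is to pass from $L^2$ to $L^1$ without any
notion of compact support, and we do this with modular theory
(Lemma~\ref{uniform}).

We then derive the imprimitivity theorem in a form which has that of
\cite{eq} as a special case. For a coaction of a regular quantum group $\G$
on $A$ and a closed quantum subgroup $\HH$, we construct a $C^*$-algebra
$A\boxtimes C_0(\G/\HH)$ that is universal for covariant representations. We
show in Theorem~\ref{imp} that
\[
A\times_\delta\Gh\times_{\hat\delta|}\HH
\qquad\text{and}\qquad A\boxtimes C_0(\G/\HH)
\]
are Morita equivalent, and that this is false for every non-regular $\G$.
Our algebra uses the universal completions of both $A$ and the homogeneous
space, a possibility mentioned in \cite[Remark 8.6]{vaes:ind}. The
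derivation is short. It combines Theorem~\ref{svn} with Vaes's reduced
imprimitivity theorem and with Fischer's method \cite{fischer} of splitting
off a copy of the compact operators. In the last section we give
applications to maximal coactions and to induced actions.

\section{Preliminaries}\label{prelim}

We follow the conventions of \cite{kv1,kv2,vaes:ind}. Square brackets denote
closed linear span, and $\ot$ is the minimal or the von Neumann tensor
product. A \emph{morphism} $A\to D$ of $C^*$-algebras is a nondegenerate
$*$-homomorphism from $A$ to the multiplier algebra $\M(D)$. A vector $\xi$
is also regarded as an operator defined on $\C$, so that
$\omega_{\xi,\eta}(x)=\langle x\xi,\eta\rangle=\eta^*x\xi$. We put
$\omega_\xi=\omega_{\xi,\xi}$.

Let $\G=(M,\Delta)$ be a locally compact quantum group with dual
$\Gh=(\hat M,\hat\Delta)$. Put $\H=L^2(\G)$, $\K=\K(\H)$, $S=C_0(\G)$ and
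$\hat S=C_r^*(\G)$. Let $J$ and $\hat J$ be the modular conjugations of the
left Haar weights, and put $S'=JSJ$, $\hat S'=\hat J\hat S\hat J$ and
$u=\hat JJ$. Then $\hat JS\hat J=S$, $J\hat SJ=\hat S$, and $u^2$ is a
scalar. The slices of the multiplicative unitaries $W\in\M(S\ot\hat S)$ and
$V\in\M(\hat S'\ot S)$ are dense in the indicated algebras, and
\begin{gather*}
\Delta(x)=W^*(1\ot x)W=V(x\ot1)V^*,\qquad
V_{21}=(1\ot u)W(1\ot u^*),\\
(\Delta\ot\id)(W)=W_{13}W_{23},\qquad
(\id\ot\hat\Delta)(W)=W_{13}W_{12},\\
(\id\ot\Delta)(V)=V_{12}V_{13}.
\end{gather*}
The corresponding unitaries for $\Gh$ are $\hat W=W_{21}^*$ and
$\hat V\in\M(S'\ot\hat S)$. The opposite quantum group $\G^\op$ has the
flipped comultiplication, and $W^\op=V_{21}^*$.

By definition, $\G$ is \emph{regular} if
$[(\id\ot\omega)(\Sigma W):\omega\in B(\H)_*]=\K$, where $\Sigma$ is the
flip. This is equivalent to $[S\hat S]=\K$ \cite[Proposition 2.6]{bsv}.
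Conjugating by $J$ and $\hat J$, we see that it is also equivalent to each of
\[
[S'\hat S]=\K,\qquad[S\hat S']=\K,\qquad[S'\hat S']=\K.
\]
In particular, regularity passes to duals, opposites and direct products.

A \emph{representation} of $\G$ in a $C^*$-algebra $D$ is a unitary
$U\in\M(S\ot D)$ with $(\Delta\ot\id)(U)=U_{13}U_{23}$. We write
$U(\omega)=(\omega\ot\id)(U)$. Representations correspond to morphisms
$C^*(\G)\to D$, and there is a dense subspace $M_*^\sharp\subseteq M_*$ with
an involution such that $U(\omega)^*=U(\omega^\sharp)$ for all $U$
\cite{kus}. If $L$ is a Hilbert space, a unitary in $M\ot B(L)$ satisfying
the representation identity automatically lies in $\M(S\ot\K(L))$. We shall
twice use the following immediate consequence of that identity: if $c$ is a
unitary, and both $U$ and one of $(1\ot c)U$, $U(1\ot c)$ are
representations, then $c=1$.

An \emph{action} of $\G$ on a $C^*$-algebra $C$ is a morphism
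$\gamma\colon C\to S\ot C$, not necessarily injective, such that
$(\Delta\ot\id)\gamma=(\id\ot\gamma)\gamma$ and $[\gamma(C)(S\ot1)]=S\ot C$.
A pair $(\mu,U)$ consisting of a morphism and a representation is
\emph{covariant} if
\[
(\id\ot\mu)\gamma(c)=U^*(1\ot\mu(c))U\qquad(c\in C).
\]
The full crossed product $C\times_\gamma\G$ is universal for covariant
pairs. The reduced one, $C\times_{\gamma,r}\G$, is its image under
$(\gamma,W\ot1)$. Both carry a \emph{dual action} $\hat\gamma$ of $\Gh^\op$,
which fixes $C$ and satisfies $(\id\ot\hat\gamma)(U)=W_{12}U_{13}$ for the
canonical representation $U$. A \emph{coaction} of $\G$ is an action of
$\Gh$.

We also need the dual weights of \cite{vaes:impl}. Let
$\alpha\colon N\to M\ot N$ be an action on a von Neumann algebra, which acts
standardly on $L^2(N)$ with conjugation $J_N$. Let $\theta$ be a normal
semifinite faithful (n.s.f.) weight on $N$ with GNS map
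$\Lambda_\theta\colon\mathcal N_\theta\to L^2(N)$. The GNS map of the dual
weight on the von Neumann crossed product is the closure of
\[
(b\ot1)\alpha(x)\longmapsto\hat\Lambda(b)\ot\Lambda_\theta(x)\in\H\ot L^2(N),
\]
where $\hat\Lambda$ is the GNS map of the left Haar weight of $\Gh$. Let
$T=\tilde J|T|$ and $\hat T=\hat J|\hat T|$ be the Tomita operators of the
dual weight and of this Haar weight. They are closed and injective. We use
the following facts.
\begin{enumerate}
\item[(V1)] The vectors $\alpha(x^*)(\eta\ot\Lambda_\theta(y))$ with
$x,y\in\mathcal N_\theta$ and $\eta\in\dom\hat T$ span a core for $T$, and
\[
T\alpha(x^*)(\eta\ot\Lambda_\theta(y))
=\alpha(y^*)(\hat T\eta\ot\Lambda_\theta(x))
\]
\cite[Lemma 3.11]{vaes:impl}.
\item[(V2)] The \emph{canonical implementation}
$U^\alpha=(\hat J\ot J_N)\tilde J$ is a representation of $\G$ on $L^2(N)$.
It does not depend on $\theta$, and
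$\alpha(x)=U^{\alpha*}(1\ot x)U^\alpha$ \cite[\S\S3--4]{vaes:impl}. (Our
$U^\alpha$ is the adjoint of the unitary used there.) In particular,
$\tilde J\alpha(x)\tilde J=1\ot J_NxJ_N$.
\item[(V3)] For the action $\Delta$ on $M$ one has $U^\Delta=W$
(\cite[Proposition 4.3]{vaes:impl}, applied to the right Haar weight).
\end{enumerate}

The next lemma converts estimates on $L^2(N)$ into estimates in $N$. Its
proof compares Tomita operators along a completely positive map, a method
familiar from Petz's work on the monotonicity of quasi-entropies \cite{petz}.

\begin{lem}\label{uniform}
Let $(z_i)$ be a bounded net of self-adjoint elements of $N$ such that
$\|z_ib\|\to0$ for every $b$ in the $C^*$-algebra $[U^\alpha(M_*)]$. Then
$\|(\omega\ot\id)\alpha(z_i)\|\to0$ for every normal state $\omega$ of $M$.
\end{lem}

\begin{proof}
Suppose this fails for $\omega$. After passing to a subnet, there are unit
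vectors $\zeta_i\in L^2(N)$ such that $(\id\ot\omega_{\zeta_i})\alpha(z_i)$
converges weak$^*$ to some $a\in M$ with $\omega(a)\ne0$. Let $e_0$ be the
support of $\omega$. Add to $\omega$ a normal semifinite weight with support
$1-e_0$ to get an n.s.f.\ weight $\theta_0$, and put
$\xi_0=\Lambda_{\theta_0}(e_0)$, so that $\omega=\omega_{\xi_0}$. Let $T_0$
be the Tomita operator in (V1) for the action $\Delta$ and the weight
$\theta_0$. Fix $\eta\in\dom\hat T$. We shall show that
\begin{equation}\label{eq:goal}
\Delta(e_0)(\eta\ot a\xi_0)=0.
\end{equation}

Fix $i$ for the moment and drop it from the notation. Let
$\Phi=(\id\ot\omega_\zeta)\alpha\colon N\to M$, and let $e$ be the support
of the state $\omega\circ\Phi$. Enlarge this state as above to an n.s.f.\
weight $\theta$. Then $\xi=\Lambda_\theta(e)$ is a unit vector with
$e\xi=J_N\xi=\xi$. By the Schwarz inequality for $\Phi$, the formula
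$\Psi_0\Lambda_\theta(y)=\Phi(y)\xi_0$ defines a contraction. Put
$\Psi=\Delta(e_0)(1\ot\Psi_0)$.

Choose an orthonormal basis $(\epsilon_k)$ of $L^2(N)$ containing $\zeta$,
and for $x\in N$ put $x_k=(1\ot\epsilon_k^*)\alpha(x)(1\ot\zeta)\in M$. The
action identity gives
\[
(\id\ot\Phi)\bigl(\alpha(x^*)(1\ot y)\bigr)=\sum_k\Delta(x_k^*)(1\ot y_k),
\]
with strong convergence. Hence, for $x,y\in\mathcal N_\theta$ and
$\eta'\in\H$,
\begin{equation}\label{eq:psi}
\Psi\,\alpha(x^*)(\eta'\ot\Lambda_\theta(y))
=\sum_k\Delta\bigl((x_ke_0)^*\bigr)
\bigl(\eta'\ot\Lambda_{\theta_0}(y_ke_0)\bigr).
\end{equation}
If $\eta'\in\dom\hat T$, then by (V1) the operator $T_0$ maps the partial
sums for $(x,\eta',y)$ to the partial sums for $(y,\hat T\eta',x)$. Since
$T_0$ is closed and (V1) describes a core for $T$, we obtain
\begin{equation}\label{eq:intertwine}
\Psi T\subseteq T_0\Psi.
\end{equation}

Now take $v=\alpha(e)(\eta\ot z\xi)$, which is the vector in (V1) with $x=e$
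and $y=ze$. From $\omega(\Phi(1-e))=0$ we get $e_0\Phi(1-e)e_0=0$, and so
$(xe)_ke_0=x_ke_0$ for all $x\in N$. Applying this to $x=1$ and $x=z$, we
see that only the term with $\epsilon_k=\zeta$ survives in \eqref{eq:psi},
and
\begin{equation}\label{eq:psiv}
\Psi v=\Delta(e_0)(\eta\ot\Phi(z)\xi_0).
\end{equation}
By (V1) and (V2),
\[
|T|v=\tilde J\alpha(ez)(\hat T\eta\ot\xi)
=(1\ot J_NezJ_N)\,U^{\alpha*}(|\hat T|\eta\ot\xi).
\]
This vector is fixed by $\alpha(e)$, since $\alpha(e)$ commutes with
$1\ot N'$ and $e\xi=\xi$. Put
$b=(\omega_{|\hat T|\eta,\eta}\ot\id)(U^{\alpha*})$. This element of
$[U^\alpha(M_*)]$ does not depend on $i$, and
\[
\langle|T|v,v\rangle=\langle J_NezJ_N\,b\xi,z\xi\rangle
=\langle J_NezJ_N\,zb\xi,\xi\rangle\le\|z\|\,\|zb\|.
\]
By the spectral theorem, $w=\chi_{[0,1]}(|T|)v$ therefore satisfies
\[
\|v-w\|^2+\|Tw\|^2\le\langle|T|v,v\rangle\le\|z\|\,\|zb\|.
\]

Restore the index $i$. The right side tends to $0$. By \eqref{eq:psiv}, the
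vectors $\Psi_iw_i$ converge weakly to $\Delta(e_0)(\eta\ot a\xi_0)$. By
\eqref{eq:intertwine} they lie in $\dom T_0$, and $T_0\Psi_iw_i\to0$. The
graph of $T_0$ is weakly closed and $T_0$ is injective, so \eqref{eq:goal}
holds.

Since $\dom\hat T$ is dense, $(\id\ot\omega_{a\xi_0})\Delta(e_0)=0$. The
right Haar weight $\psi$ is invariant on all positive elements
\cite[Proposition 3.1]{kv2}, so $\psi(e_0)\|a\xi_0\|^2=0$. Thus $a\xi_0=0$,
which contradicts $\omega(a)\neq0$.
\end{proof}

We want to apply this to two-sided translation, so we need the canonical
implementation for a direct product. Krajczok \cite{kra} has recently proved
a general functoriality theorem for canonical implementations. The case we
need has a short direct proof.

\begin{lem}\label{product}
Let $\alpha_1$ and $\alpha_2$ be commuting actions of $\G_1$ and $\G_2$ on
$N$, and let $\alpha=(\id\ot\alpha_2)\alpha_1$ be the resulting action of
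$\G_1\times\G_2$. Then $U^\alpha=U^{\alpha_1}_{13}U^{\alpha_2}_{23}$.
\end{lem}

\begin{proof}
Write $U,A,B$ for $U^\alpha,U^{\alpha_1},U^{\alpha_2}$, and omit the leg
$L^2(N)$ from the notation. The action $\alpha_1$ induces an action $\beta$
of $\G_1$ on the crossed product of $N$ by $\alpha_2$, and the crossed
product by $\beta$ is the crossed product of $N$ by $\alpha$. The GNS maps of
the iterated dual weight and of the dual weight for $\alpha$ agree on the
common core spanned by the elements $(b_1\ot b_2\ot1)\alpha(x)$. They
therefore have the same modular conjugation, which means that
$U_{12}=B_2U^\beta$. So $B_2^*U_{12}$ is a representation of $\G_1$. By
symmetry, $A_1^*U_{12}$ is a representation of $\G_2$. Thus
\[
(\Delta_1\ot\id)(U)=U_{12}B_2^*U_{1'2},\qquad
(\id\ot\Delta_2)(U)=U_{12}A_1^*U_{12'}.
\]
Apply $\Delta_2$ to the first equation and compare with
$(\Delta_1\ot\Delta_2)(U)=U_{12}U_{1'2'}$. After cancelling we get
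\[
(A_1^*U_{12'}B_{2'}^*)(B_2^*U_{1'2}A_{1'}^*)=1.
\]
The two factors share only the omitted leg, so $A_1^*U_{12}=cB_2$ for a
unitary $c$ on $L^2(N)$. Both $B$ and $cB$ are representations, so $c=1$.
\end{proof}

Write $\Delta^{(2)}=(\Delta\ot\id)\Delta$.

\begin{cor}\label{twosided}
Let $(y_i)$ be a bounded net in $M$ with $\|y_ibb'\|\to0$ for all
$b\in\hat S$ and $b'\in\hat S'$. Then
$\|(\omega\ot\id\ot\omega)\Delta^{(2)}(y_i^*y_i)\|\to0$ for every
$\omega\in M_*^+$.
\end{cor}

\begin{proof}
The actions $\Delta$ of $\G$ and $\Delta^\op$ of $\G^\op$ on $M$ commute. By
(V3) their canonical implementations are $W$ and $V_{21}^*$. By
Lemma~\ref{product}, the resulting action $\alpha$ of $\G\times\G^\op$
satisfies $[U^\alpha((M\ot M)_*)]=[\hat S\hat S']$. Apply
Lemma~\ref{uniform} to $\alpha$ and $z_i=y_i^*y_i$.
\end{proof}

\section{The Stone--von Neumann theorem}\label{sec:svn}

In this section $\G$ is regular. A \emph{Heisenberg pair} in $D$ consists of
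a representation $U$ of $\G$ and a representation $X$ of $\Gh$ in $D$ such
that
\begin{equation}\label{eq:heis}
X_{23}U_{13}W_{12}=U_{13}X_{23}.
\end{equation}
If $X=(\id\ot\mu)(\hat W)$ for a morphism $\mu\colon S\to D$, this says
exactly that $(\mu,U)$ is covariant for the action $\Delta$. The
\emph{standard pair} is $(W,\hat W)$ in $\K$.

\begin{thm}\label{svn}
Let $\G$ be a regular locally compact quantum group. For every Heisenberg
pair $(U,X)$ in a $C^*$-algebra $D$ there is a unique morphism
$\kappa\colon\K\to D$ such that
\[
U=(\id\ot\kappa)(W)\qquad\text{and}\qquad X=(\id\ot\kappa)(\hat W).
\]
In particular $C_0(\G)\times_\Delta\G\cong\K$, that is, $\G$ is strongly
regular.
\end{thm}

Let $\PP=\G\times\Gh$. This is a regular quantum group with von Neumann
algebra $N=M\ot\hat M$ and multiplicative unitaries
$W^\PP=W_{13}\hat W_{24}$ and $V^\PP=V_{13}\hat V_{24}$. We mark its other
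data by a subscript $\PP$. Put
\[
\Omega=W_{32}\in N\ot N,\qquad\Gamma(x)=\Omega\Delta_\PP(x)\quad(x\in N).
\]
Here $\Omega$ is the usual cocycle of the Heisenberg double (compare
\cite{lu}). Both $(\Omega\ot1)(\Delta_\PP\ot\id)(\Omega)$ and
$(1\ot\Omega)(\id\ot\Delta_\PP)(\Omega)$ equal the unitary
$\Omega^{(2)}=W_{32}W_{54}W_{52}$. Hence $\Gamma$ is coassociative, and
$N_*$ is a Banach algebra with the product
\[
fg=(g\ot f)\circ\Gamma.
\]

Given a Heisenberg pair, put $Z=X_{23}^*U_{13}^*$. By \eqref{eq:heis},
\[
Z_{125}^*Z_{345}^*=U_{15}X_{25}U_{35}X_{45}
=U_{15}U_{35}X_{25}X_{45}W_{32}^*,
\]
that is, $(\Gamma\ot\id)(Z)=Z_{345}Z_{125}$. So
\[
\sigma\colon N_*\to\M(D),\qquad\sigma(f)=(f\ot\id)(Z),
\]
is a contractive homomorphism. Let $\sigma_0$ be the one given by the
standard pair. Its range is dense in $[S\hat S]=\K$.

\begin{lem}\label{injective}
The homomorphism $\sigma_0$ is injective.
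\end{lem}

\begin{proof}
We have $\sigma_0(h)=(h\ot\id)(W_{32}W_{13}^*)$. For $a'\in S'$ and
$b'\in\hat S'$ this gives
\[
a'\sigma_0(h)b'=(h\ot\id)\bigl(W_{32}(1\ot1\ot a'b')W_{13}^*\bigr).
\]
If $\sigma_0(h)=0$, then by regularity the right side still vanishes when
$a'b'$ is replaced by any rank-one operator. Taking matrix coefficients
gives $h\bigl((\id\ot\omega)(W^*)\ot(\omega'\ot\id)(W)\bigr)=0$ for all
vector functionals $\omega,\omega'$. So $h$ vanishes on $S\ot\hat S$, and
$h=0$.
\end{proof}

Put $\mathcal W=\Omega W^{\PP*}$ and $\mathcal V=\Omega V^\PP$, so that
\[
\Gamma(x)=\mathcal W(1\ot x)W^\PP=\mathcal V(x\ot1)V^{\PP*}.
\]
Let $\mathcal C_l=[(f\ot\id)(\mathcal W):f\in N_*]$ and
$\mathcal C_r=[(\id\ot f)(\mathcal V):f\in N_*]$.

\begin{lem}\label{ltwo}
If $c\in\mathcal C_l$ and $c'\in\mathcal C_r$, then $cc'$ is a compact
operator on $\H\ot\H$.
\end{lem}

\begin{proof}
We have
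$\mathcal W=W_{32}W_{42}W_{13}^*=(\Delta\ot\id)(W)_{342}\,W_{13}^*$. Since
$V$ commutes with $\hat S\ot1$,
\[
\mathcal C_l=[\Delta(S)(\hat S\ot1)]=V([S\hat S]\ot1)V^*=V(\K\ot1)V^*.
\]
Next, $V_{13}V_{12}=(\id\ot\Delta)(V)_{132}=W_{32}^*V_{12}W_{32}$, and
$V_{12}$ commutes with $\hat V_{24}$. So
$\mathcal V=W_{32}V_{13}\hat V_{24}=V_{12}W_{32}\hat V_{24}V_{12}^*$, and
\[
\mathcal C_r=V(1\ot[\hat SS'])V^*=V(1\ot\K)V^*.\qedhere
\]
\end{proof}

Fix $f\in N_*$, and define bounded maps on $N$ by
\[
P_l(x)=(f\ot\id)\Gamma(x),\qquad P_r(x)=(\id\ot f)\Gamma(x).
\]
Since $N$ acts standardly, $f=\omega_{\xi,\xi'}$ for some
$\xi,\xi'\in\H\ot\H$.

\begin{lem}\label{approx}
For $b\in\hat S_\PP$, the map $x\mapsto P_l(x)b$ is a limit, uniformly on
the unit ball of $N$, of finite sums of maps $x\mapsto cxb_1$ with
$c\in\mathcal C_l$ and $b_1\in\hat S_\PP$. The same holds with
$P_r,\mathcal C_r,\hat S'_\PP$ in place of $P_l,\mathcal C_l,\hat S_\PP$.
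\end{lem}

\begin{proof}
In this proof $W$ stands for $W^\PP$, and each leg is a copy of $\H\ot\H$.
We may assume that $b=(\omega_{\eta,\eta'}\ot\id)(W)$. By the pentagon
equation,
\begin{align*}
P_l(x)b&=(\xi'^*\ot\eta'^*\ot1)\,\mathcal W_{13}\,x_3\,W_{13}W_{23}\,
(\xi\ot\eta\ot1)\\
&=(\xi'^*\ot\eta'^*\ot1)\,\mathcal W_{13}W_{12}^*\,x_3\,W_{23}\,
\bigl(W(\xi\ot\eta)\ot1\bigr).
\end{align*}
Approximate $W(\xi\ot\eta)$ by a finite sum of tensors $\zeta\ot\zeta'$.
Each of them contributes the map
\[
x\longmapsto(\xi'^*\ot1)\,\mathcal W\,(k\ot x)\,W\,(\zeta'\ot1),
\qquad k=(1\ot\eta'^*)W^*(\zeta\ot1).
\]
Now $k^*=(\id\ot\omega_{\eta',\zeta})(\Sigma W)$ is compact because $\PP$ is
regular. Approximating $k$ by finite sums of rank-one operators gives maps
of the required form. For the second statement, note that
$P_r(x)=(f\ot\id)(\mathcal V_{21}(1\ot x)W^\op)$ with
$W^\op=V^{\PP*}_{21}$, and apply the same argument to the regular quantum
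group $\PP^\op$.
\end{proof}

\begin{prop}\label{compact}
For $f\in N_*$, define $\Theta_f\colon N_*\to N_*$ by $\Theta_f(h)=fhf$.
Then $\Theta_f^2$ is a compact operator.
\end{prop}

\begin{proof}
The adjoint of $\Theta_f$ is $P=P_lP_r$, that is,
\[
P(x)=(f\ot\id\ot f)\bigl(\Omega^{(2)}\Delta_\PP^{(2)}(x)\bigr).
\]
It suffices to show that $\|P^2(x_i)\|\to0$ for every bounded weak$^*$-null
net $(x_i)$ in $N$. Indeed, $P^2$ is then weak$^*$-to-norm continuous on the
unit ball, hence compact, and Schauder's theorem applies.

First, if $k$ is a compact operator on $\H\ot\H$ and $b_1\in\hat S_\PP$, then
\begin{equation}\label{eq:local}
\|kx_ib_1\|\to0.
\end{equation}
To see this, we may assume that $k=k'a'$ with $k'$ compact and
$a'\in S'_\PP$. Then $kx_ib_1=k'x_i(a'b_1)$, and $a'b_1$ is compact by
regularity.

Let $b\in\hat S_\PP$ and $b'\in\hat S'_\PP$. These two algebras commute, so
both parts of Lemma~\ref{approx} can be applied in turn. They show that
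$x\mapsto P(x)bb'$ is a uniform limit on bounded sets of finite sums of maps
\[
x\longmapsto cc'xb_1b_1',\qquad
c\in\mathcal C_l,\ c'\in\mathcal C_r,\ b_1\in\hat S_\PP,\ b_1'\in\hat S'_\PP.
\]
By Lemma~\ref{ltwo} and \eqref{eq:local}, the net $y_i=P(x_i)$ therefore
satisfies $\|y_ibb'\|\to0$. Since $\Omega^{(2)}$ is unitary,
\[
\|P(y_i)\|^2\le\|\xi'\|^4\,
\bigl\|(\omega_\xi\ot\id\ot\omega_\xi)\Delta_\PP^{(2)}(y_i^*y_i)\bigr\|.
\]
The right side tends to $0$ by Corollary~\ref{twosided}, applied to $\PP$.
\end{proof}

The use of compact two-sided multiplications to control spectra goes back to
the theory of compact Banach algebras \cite{alex}. We need only the Riesz
theory of compact operators.

\begin{proof}[Proof of Theorem~\ref{svn}]
Suppose first that $f\in N_*$ and that $\sigma(f)$ is self-adjoint. Let $r$
be the spectral radius of $\Theta_f$. From
\[
\|\sigma(f)\|^{2n+1}=\|\sigma(\Theta_f^nf)\|\le\|\Theta_f^n\|\,\|f\|
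\]
we get $\|\sigma(f)\|^2\le r$. If $r>0$, Proposition~\ref{compact} provides
$h\ne0$ and $t\in\C$ with $|t|=r^2$ and $f^2hf^2=th$. Then
$r^2\|\sigma_0(h)\|\le\|\sigma_0(f)\|^4\|\sigma_0(h)\|$, and
$\sigma_0(h)\neq0$ by Lemma~\ref{injective}. So in all cases
\begin{equation}\label{eq:norm}
\|\sigma(f)\|\le\|\sigma_0(f)\|.
\end{equation}

Let $\mathcal D$ be the space of those $g\in N_*$ for which there is
$g^*\in N_*$ with $\sigma(g^*)=\sigma(g)^*$ and
$\sigma_0(g^*)=\sigma_0(g)^*$. We claim that $\mathcal D$ is dense. Write
$\overline\omega(x)=\overline{\omega(x^*)}$, and note that
$U_{13}^*X_{23}^*=W_{12}Z$ by \eqref{eq:heis}. For $\omega\in M_*^\sharp$
and $\nu\in\hat M_*^\sharp$ we get
\[
\sigma(\overline\omega\ot\overline\nu)^*=U(\omega)X(\nu)
=U(\omega^\sharp)^*X(\nu^\sharp)^*
=\bigl(\overline{\omega^\sharp}\ot\overline{\nu^\sharp}\ot\id\bigr)(W_{12}Z).
\]
This holds for every Heisenberg pair, so
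$\overline\omega\ot\overline\nu\in\mathcal D$, which proves the claim.

Applying \eqref{eq:norm} to $f=g^*g$ gives $\|\sigma(g)\|\le\|\sigma_0(g)\|$
for $g\in\mathcal D$, and hence for all $g\in N_*$. Thus
$\sigma_0(g)\mapsto\sigma(g)$ extends to a $*$-homomorphism
$\kappa\colon\K\to\M(D)$. It is nondegenerate because its range is
$[X(\hat M_*)U(M_*)]$. Put $U'=(\id\ot\kappa)(W)$ and
$X'=(\id\ot\kappa)(\hat W)$. By construction $U_{13}X_{23}=U'_{13}X'_{23}$.
So $U'^*_{13}U_{13}=X'_{23}X_{23}^*$, and this unitary must have the form
$1\ot1\ot c$. As $U$ and $U'$ are both representations, $c=1$. Hence $U=U'$
and $X=X'$. Uniqueness follows from $[S\hat S]=\K$.

For the universal covariant pair in $S\times_\Delta\G$, the map $\kappa$
sends the simple algebra $\K$ onto $S\times_\Delta\G$, and so is an
isomorphism.
\end{proof}

In the next section we use the theorem for the opposite commutation relation.

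\begin{cor}\label{anti}
Representations $U$ of $\G$ and $X$ of $\Gh$ in $D$ satisfy
\begin{equation}\label{eq:anti}
X_{23}U_{13}X_{23}^*=W_{12}U_{13}
\end{equation}
if and only if $U=(\id\ot\kappa)(V_{21})$ and $X=(\id\ot\kappa)(\hat W)$ for
a morphism $\kappa\colon\K\to D$. This morphism is unique.
\end{cor}

\begin{proof}
Rewrite \eqref{eq:anti} as $U_{13}X_{23}^*U_{13}^*=X_{23}^*W_{12}$. If
$X=(\id\ot\nu)(\hat W)$ for a morphism $\nu\colon S\to D$, this means that
$U(1\ot\nu(a))U^*=(\id\ot\nu)\Delta^\op(a)$ for all $a\in S$. In other
words, $(\nu,U^*)$ is covariant for the action $\Delta^\op$ of $\G^\op$. In
this case the assertion is Theorem~\ref{svn} for $\G^\op$, since
$W^\op=V_{21}^*$.

It remains to see that \eqref{eq:anti} forces $X$ to have this form. The
representation identity for $X$ can be written as
$X_{23}^*W_{12}=X_{13}W_{12}X_{13}^*$. So $X_{23}^*=Y_{13}W_{12}Y_{13}^*$,
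where $Y=U^*X\in\M(\K\ot D)$. Slicing the second leg shows that
$Y(a\ot1)Y^*=1\ot\nu(a)$ defines the required morphism $\nu$.
\end{proof}

\section{The imprimitivity theorem}\label{main}

Fix a coaction $\delta\colon A\to\hat S\ot A$. Let $(C,\gamma)$ be an action
of $\G$. We call a morphism $m\colon C\to S\ot D$ \emph{equivariant} if
$(\Delta\ot\id)m=(\id\ot m)\gamma$, and we use the same term for morphisms
$A\to\hat S\ot D$. Each morphism $\pi\colon A\to D$ gives an equivariant
morphism $(\id\ot\pi)\delta$, but there may be others. Equivariant morphisms
take the place of the representations of a Fell bundle; see
Remark~\ref{groups}.

\begin{defn}\label{covariant}
A \emph{covariant representation of $(A,C)$} in $D$ is a pair of equivariant
morphisms $p\colon A\to\hat S\ot D$ and $m\colon C\to S\ot D$ such that
\[
p(A)\quad\text{commutes with}\quad(u\ot1)m(C)(u^*\ot1)
\quad\text{in }\M(\K\ot D).
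\]
We write $A\boxtimes C$ for a $C^*$-algebra $F$ with a covariant
representation such that every covariant representation in every $D$ arises
from it by applying $\id\ot\phi$ for a unique morphism $\phi\colon F\to D$.
\end{defn}

Such an algebra is unique up to isomorphism if it exists. Commutation
conditions of this kind also underlie the maximal twisted tensor products of
\cite{rt}.

\begin{lem}\label{equivariant}
A morphism $m\colon C\to\K\ot D$ is an equivariant morphism $C\to S\ot D$ if
and only if $m(C)$ commutes with $S'\ot1$ and $(m,W\ot1)$ is covariant.
\end{lem}

\begin{proof}
Represent $D$ faithfully on a Hilbert space $L$. The first condition says
that $m(C)\subseteq M\ot B(L)$, and in that case
\[
W_{12}^*(1\ot m(c))W_{12}=(\Delta\ot\id)m(c)=V_{12}m(c)_{13}V_{12}^*.
\]
So the two conditions are necessary. If they hold, then $m$ satisfies the
equivariance identity. Moreover, $(\id\ot m)\gamma$ is a morphism
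$C\to\K\ot S\ot D$, because $V\in\M(\K\ot S)$. The slices of $\gamma(C)$ span
a dense subspace of $C$. Slicing the first leg therefore gives
$m(C)\subseteq\M(S\ot D)$ and $[m(C)(S\ot D)]=S\ot D$.
\end{proof}

Both sides of the imprimitivity theorem will be expressed through one
auxiliary construction. Let $\beta\colon B\to\hat S\ot B$ be an action of
$\Gh^\op$. A \emph{balanced triple} in $D$ consists of morphisms
$\tau\colon B\to D$ and $\pi\colon A\to D$ with commuting ranges, and a
representation $X$ of $\Gh$ in $D$, such that
\[
X(1\ot\tau(b))X^*=(\id\ot\tau)\beta(b),\qquad
X^*(1\ot\pi(a))X=(\id\ot\pi)\delta(a).
\]
Since $(\tau,X^*)$ and $(\pi,X)$ are covariant pairs,
$[\tau(B)\pi(A)X(\hat M_*)]$ is a $C^*$-algebra. As for full crossed
products, summing over the cyclic triples on Hilbert spaces gives a
$C^*$-algebra of this form that is universal for balanced triples. We denote
it by $B\diamond A$.

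\begin{lem}\label{morita}
\begin{enumerate}
\item[(i)] An equivariant surjection $B\to B'$ whose kernel is contained in
$\ker\beta$ induces an isomorphism $B\diamond A\cong B'\diamond A$.
\item[(ii)] If $B_1$ and $B_2$ are equivariantly Morita equivalent, then
$B_1\diamond A$ and $B_2\diamond A$ are Morita equivalent.
\end{enumerate}
\end{lem}

\begin{proof}
In every balanced triple $\tau$ vanishes on $\ker\beta$. This proves (i).

For (ii) we pass to the linking algebra. It suffices to take a full
projection $q\in\M(B)$ with $\beta(q)=1\ot q$ and to identify
$qBq\diamond A$ with a full corner of $B\diamond A$. In any balanced triple,
$\tau(q)$ commutes with $\pi(A)$ and with $X$. So $q$ defines a full
projection in $\M(B\diamond A)$, and compression gives a surjection of
$qBq\diamond A$ onto the corresponding corner. This surjection is injective
provided that every balanced triple $(\tau,\pi,X)$ for $qBq$ on a Hilbert
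space $L$ is the compression of one for $B$.

Let $L'=Bq\ot_{qBq}L$, let $\tau'$ be the representation of $B$ by left
multiplication, and put $\pi'(a)=1\ot\pi(a)$. Identify $L$ with
$\tau'(q)L'$. For $b\in Bq$ and $v\in\H\ot L$ set
\[
X'(1\ot\tau'(b))v=(\id\ot\tau')(\beta(b))\,Xv.
\]
This defines an isometry of $\H\ot L'$, by covariance of $(\tau,X^*)$. It is
onto because $[\beta(B)(\hat S\ot1)]=\hat S\ot B$. It commutes with
$\hat M'\ot1$, extends $X$, and intertwines $1\ot\tau'$ with
$(\id\ot\tau')\beta$.

Both $(\hat\Delta\ot\id)(X')$ and $X'_{13}X'_{23}$ intertwine $1\ot1\ot\tau'$
with $(\hat\Delta\ot\tau')\beta$, and they agree on $\H\ot\H\ot L$. Since
$[\tau'(B)L]=L'$, they are equal. Likewise, $(1\ot\pi'(a))X'$ and
$X'(\id\ot\pi')\delta(a)$ both intertwine $1\ot\tau'$ with
$(\id\ot\tau')\beta$ and agree on $\H\ot L$, so they are equal. Hence
$(\tau',\pi',X')$ is the required triple.
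\end{proof}

\begin{prop}\label{stable}
Let $\G$ be regular. Then $A\boxtimes C$ exists for every action
$(C,\gamma)$ of $\G$, and
\[
(C\times_\gamma\G)\diamond A\cong\K\ot(A\boxtimes C).
\]
\end{prop}

\begin{proof}
Put $E=(C\times_\gamma\G)\diamond A$. By the definition of the dual action,
morphisms defined on $E$ correspond to quadruples $(\mu,U,\pi,X)$ such that
\begin{enumerate}
\item[(a)] $U$ and $X$ satisfy \eqref{eq:anti};
\item[(b)] $(\pi,X)$ is covariant and $1\ot\pi(A)$ commutes with $U$;
\item[(c)] $(\mu,U)$ is covariant and $1\ot\mu(C)$ commutes with $X$;
\item[(d)] $\pi(A)$ commutes with $\mu(C)$.
\end{enumerate}
Corollary~\ref{anti}, applied to the universal quadruple, gives a morphism
$\kappa\colon\K\to E$. Let $F$ be the corner of $E$ cut out by the image of a
rank-one projection. Matrix units identify $E$ with $\K\ot F$ in such a way
that $\kappa(k)=k\ot1$. The morphisms $E\to\K\ot D$ that send each
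$\kappa(k)$ to $k\ot1$ are then exactly the maps $\id\ot\phi$, where
$\phi\colon F\to D$ is a morphism. They correspond to the quadruples in
$\K\ot D$ with $U=V_{21}\ot1$ and $X=\hat W\ot1$.

For these $U$ and $X$, condition (a) holds. By Lemma~\ref{equivariant} for
$\Gh$, condition (b) says that $p=\pi$ is an equivariant morphism
$A\to\hat S\ot D$. Since $V_{21}=(1\ot u)W(1\ot u^*)$ and $u^*Su=S'$, the
same lemma shows that (c) holds exactly when $m=\Ad(u^*\ot1)\circ\mu$ is an
equivariant morphism $C\to S\ot D$. Finally, (d) is the commutation
condition of Definition~\ref{covariant}. So $F$ has the universal property
of $A\boxtimes C$.
\end{proof}

Now let $\HH$ be a \emph{closed quantum subgroup} of $\G$ in the sense of
\cite{vaes:ind}. It is given by a normal unital embedding
$\iota\colon L^\infty(\widehat\HH)\to\hat M$ that intertwines the
comultiplications. Put $W^\iota=(\id\ot\iota)(W^\HH)$. Composing the dual
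action on $C^*(\HH)=\C\times\HH$ with $\iota\ot\id$ gives an action $\beta$
of $\Gh^\op$. It satisfies $(\id\ot\beta)(R)=W^\iota_{12}R_{13}$ for the
universal representation $R$ of $\HH$, and it descends to $C^*_r(\HH)$.

We use the following result of Vaes
\cite[Theorems 6.1 and 6.2]{vaes:ind}. It is proved there for strongly
regular $\G$, so by Theorem~\ref{svn} it applies to all regular $\G$.
\begin{enumerate}
\item[(V4)] The von Neumann algebra of right $\HH$-invariant elements of $M$
contains a canonical strongly dense $C^*$-subalgebra $C_0(\G/\HH)$ on which
$\Delta$ restricts to an action of $\G$. The algebras
$C_0(\G/\HH)\times_r\G$ and $C_r^*(\HH)$ are Morita equivalent,
equivariantly for the dual action and $\beta$.
\end{enumerate}
For groups, $C_0(\G/\HH)$ has its usual meaning.

The dual action $\hat\delta$ on $A\times_\delta\Gh$ is an action of
$\G^\op$, that is, a right action of $\G$. Its restriction $\hat\delta|$ to
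$\HH$ fixes $A$ and satisfies $(\id\ot\hat\delta|)(X)=W^{\iota*}_{21}X_{13}$.
We write $A\times_\delta\Gh\times_{\hat\delta|}\HH$ for the full crossed
product by this right action.

\begin{thm}\label{imp}
Let $\G$ be a locally compact quantum group.
\begin{enumerate}
\item[(i)] Suppose that $\G$ is regular. Then for every coaction
$(A,\delta)$ of $\G$ and every closed quantum subgroup $\HH$, the full
crossed product $A\times_\delta\Gh\times_{\hat\delta|}\HH$ is Morita
equivalent to $A\boxtimes C_0(\G/\HH)$.
\item[(ii)] If $\G$ is not regular, this conclusion fails for $A=\C$ and
$\HH=\G$, where $C_0(\G/\G)=\C$.
\end{enumerate}
\end{thm}

\begin{proof}
The representations of $\HH^\op$ are the adjoints of the representations $R$
of $\HH$. So $A\times_\delta\Gh\times_{\hat\delta|}\HH$ is universal for
triples $(R,\pi,X)$ in which $(\pi,X)$ is covariant, $R$ commutes with
$1\ot\pi(A)$, and $R_{13}X_{23}R_{13}^*=W^{\iota*}_{12}X_{23}$. The last
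relation is equivalent to $X_{23}R_{13}X_{23}^*=W^\iota_{12}R_{13}$. These
are exactly the balanced triples for $(C^*(\HH),\beta)$, so
\begin{equation}\label{eq:left}
A\times_\delta\Gh\times_{\hat\delta|}\HH=C^*(\HH)\diamond A.
\end{equation}

(i) Let $(\mu,U)$ be the universal covariant pair for an action
$(C,\gamma)$. Since $W_{12}U_{13}=U_{23}W_{12}U_{23}^*$, the morphism
$\Ad U^*\circ\hat\gamma$ is the integrated form of
$((\id\ot\mu)\gamma,W\ot1)$. Hence $\ker\hat\gamma$ contains the kernel of
the regular representation. Applied to the trivial action of $\HH$ on $\C$,
this also shows that $\ker\beta$ contains the kernel of
$C^*(\HH)\to C_r^*(\HH)$.

Take $C=C_0(\G/\HH)$, and write $\sim$ for Morita equivalence.
Lemma~\ref{morita}, (V4) and Proposition~\ref{stable} give
\begin{align*}
C^*(\HH)\diamond A&\cong C_r^*(\HH)\diamond A
\sim(C\times_r\G)\diamond A\\
&\cong(C\times\G)\diamond A\cong\K\ot(A\boxtimes C).
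\end{align*}
Together with \eqref{eq:left}, this proves (i).

(ii) The pair $(\C,\C)$ has exactly one covariant representation in each
$D$, so $\C\boxtimes\C=\C$ for every $\G$. The pair $(V_{21},\hat W)$
satisfies \eqref{eq:anti} for every $\G$. It gives a representation of
$C^*(\G)\diamond\C$ on $\H$ with image $[\hat S'S]$, and this representation
is irreducible because $\hat M\cap M'=\C$. If $C^*(\G)\diamond\C$ is Morita
equivalent to $\C$, it is isomorphic to the compact operators on some Hilbert
space. Then $[\hat S'S]=\K$, so $\G$ is regular.
\end{proof}

\begin{rem}\label{groups}
Let us check that Theorem~\ref{imp} contains the Morita equivalence of
\cite[Theorem 3.1]{eq}. Let $\A$ be a Fell bundle over a discrete group $G$,
and put $A=C^*(\A)$ and $\delta(a_s)=\lambda_s\ot a_s$. Then
$A\times_\delta\widehat G$ is the crossed product considered in \cite{eq},
and $\hat\delta$ is right translation.

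Let $p\colon A\to C_r^*(G)\ot D$ be equivariant. Then
$z=(\lambda_s^*\ot1)p(a_s)$ satisfies $(\hat\Delta\ot\id)(z)=1\ot z$.
Applying the canonical trace to the first leg gives $z\in1\ot\M(D)$. So
$p(a_s)=\lambda_s\ot\pi(a_s)$, where $\pi$ is a homomorphism of $\A$, and
hence of $A$. Evaluation at the identity shows that the equivariant
morphisms of $c_0(G/H)$ have the form
$m(f)=\sum_t\chi_t\ot\mu(f(t\,\cdot))$ for a morphism $\mu$. Since
$u\chi_tu^*=\chi_{t^{-1}}$, the condition of Definition~\ref{covariant}
becomes
\[
\pi(a_s)\mu(\chi_{tH})=\mu(\chi_{stH})\pi(a_s).
\]
This is the covariance condition of \cite{eq}. By
\cite[Proposition 2.7]{eq}, therefore,
$A\boxtimes c_0(G/H)=C^*(\A\times G/H)$.
\end{rem}

\section{Applications to maximal coactions and induced actions}\label{appl}

Let $\G$ be regular. The triple $(V_{21}\ot1,\delta,\hat W\ot1)$ defines the
canonical surjection
\[
A\times_\delta\Gh\times_{\hat\delta}\G\to\K\ot A,
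\]
and $\delta$ is called \emph{maximal} if this map is injective
\cite{ekq,fischer,vaes:ind}. Maximality of the trivial coaction on $\C$ is
equivalent to strong regularity \cite[Proposition 2.2]{hhkt}, so even this
case of the next corollary depends on Theorem~\ref{svn}. Put
$A^m=A\boxtimes\C$. This algebra is universal for the equivariant morphisms
of $A$, and it plays the part of $C^*(\A)$.

\begin{cor}\label{katayama}
For every coaction $(A,\delta)$ of a regular locally compact quantum group
$\G$,
\[
A\times_\delta\Gh\times_{\hat\delta}\G\cong\K\ot A^m.
\]
The coaction $\delta$ is maximal if and only if, for every $D$, each
equivariant morphism $A\to\hat S\ot D$ equals $(\id\ot\pi)\delta$ for a
unique morphism $\pi\colon A\to D$. In particular, all trivial coactions of
$\G$ are maximal.
\end{cor}

\begin{proof}
The isomorphism follows from \eqref{eq:left} for $\HH=\G$ and
Proposition~\ref{stable} for $C=\C$. By the proof of that proposition, the
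canonical surjection is $\id\ot\phi$, where $\phi\colon A^m\to A$
corresponds to the equivariant morphism $\delta$. So $\delta$ is maximal
exactly when $\phi$ is an isomorphism, that is, when $(A,\delta)$ itself has
the universal property of $A^m$. If $\delta$ is trivial, equivariance of $p$
reads $(\hat\Delta\ot\id)p(a)=1\ot p(a)$. Ergodicity of $\hat\Delta$ then
gives $p=1\ot\pi$.
\end{proof}

Thus, for a maximal coaction, the morphism $p$ in Definition~\ref{covariant}
amounts to an ordinary morphism defined on $A$.

We finish with the theorems of Mackey and Green. For an injective action of
$\HH$ on a $C^*$-algebra $B$, let $\Ind B$ be the induced $\G$-algebra of
\cite[\S7]{vaes:ind}.

\begin{cor}\label{green}
Let $\HH$ be a closed quantum subgroup of a regular locally compact quantum
group $\G$. Then there are Morita equivalences of full crossed products
\[
C_0(\G/\HH)\times\G\sim C^*(\HH)\qquad\text{and}\qquad
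(\Ind B)\times\G\sim B\times\HH.
\]
\end{cor}

\begin{proof}
For strongly regular $\G$ these are
\cite[Theorems 6.2 and 7.3]{vaes:ind}. Apply Theorem~\ref{svn}.
\end{proof}

\end{document}
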